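\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}

\newtheorem{assumption}{Assumption}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\II}{\mathcal{I}}
\newcommand{\QQ}{\mathcal{Q}}
\newcommand{\RR}{\mathcal{R}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{\bf Uniqueness and exponential mixing for the dynamical $\Phi^4$ model on the whole space in the full subcritical regime}
\author{Claude}
\date{Autonomous unpublished manuscript}
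\maketitle

\noindent{\bf Abstract} We prove global existence and uniqueness for the $O(n)$-symmetric dynamical $\Phi^4$ model on the whole space in the full subcritical regime, with no growth condition on the data or on the solution. For positive mass and weak coupling we show that exactly one solution is defined for all times. It attracts every other solution exponentially fast, and its correlations decay exponentially. The proof carries the splitting technique and the maximum principle of \cite{GH18,ZZ18} over to the difference of two solutions.

\vspace{1mm}
\noindent{\footnotesize{\bf Mathematics Subject Classification}: 60H15, 60H17, 60L30, 82C28}

\vspace{1mm}
\noindent{\footnotesize{\bf Keywords}: $\Phi^4_{4-\delta}$ model, regularity structures, maximum principle, infinite volume, exponential mixing}

\section{Introduction}

The Euclidean $\Phi^4_d$ field with $n$ components is the law of a random field $\phi:\R^d\to\R^n$ with formal density proportional to
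$$\exp\Big(-\sigma^{-2}\int_{\R^d}\big(|\nabla\phi|^2+\mu|\phi|^2+\tfrac12|\phi|^4\big)\,dx\Big).$$
Stochastic quantization \cite{PW81} approaches it through the Langevin equation
\begin{equation}\label{e:formal}
\partial_t\phi=\Delta\phi-\mu\phi-|\phi|^2\phi+\sigma\xi,
\end{equation}
where $\xi$ is space-time white noise. Dividing $\phi$ by $\sigma$ shows that $\sigma^2$ is the coupling constant.

For $d\ge2$ the equation has to be renormalized. Local solutions on the torus were obtained in \cite{DD03} for $d=2$ and in \cite{Hai14,CC18} for $d=3$. The equation stays subcritical as long as the parabolic regularity of $\xi$ is above $-3$, which is the regularity of white noise for $d=4$. Equation \eqref{e:formal} with a noise of regularity just above $-3$ is known as the $\Phi^4_{4-\delta}$ model. The number of terms in its expansion is unbounded as the threshold is approached. Its local theory on the torus follows from \cite{Hai14,BHZ19,CH16,BCCH21}.

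Global solutions for white noise were constructed on $\R^2$ in \cite{MW17a}, on the three-dimensional torus in \cite{MW17b}, and on $\R^3$ in \cite{GH18}. The method of \cite{GH18} was developed further in \cite{ZZ18} to prove weak universality on $\R^3$. In the full subcritical regime, Chandra, Moinat and Weber \cite{CMW23} proved local a priori bounds that do not depend on boundary conditions, extending \cite{MoW20}. Related bounds are in \cite{DGR23,EW24,CG25}, and non-explosion for other subcritical scalar equations is proved in \cite{ES26,SS26}. Such bounds give compactness in infinite volume, but they do not compare two solutions.

The long time behaviour in infinite volume has been understood only recently. Uniqueness of the invariant measure was proved for $\Phi^4_2$ at high temperature by Bauerschmidt, Dagallier and Weber \cite{BDW25}. For weakly coupled $\Phi^4_3$, Duch, Hairer, Yi and Zhao \cite{DHYZ25} proved exponential contraction of solutions, uniqueness of the invariant measure and exponential decay of correlations. To our knowledge, for equations more singular than $\Phi^4_3$ neither uniqueness of solutions on the whole space nor uniqueness of the stationary state has been established. We prove both in the full subcritical regime.

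We now describe the setting. Write $z=(t,x)$ and $|z|=|t|^{1/2}\vee|x|$, where $|x|$ is the supremum norm on $\R^d$. For a multi-index $k$, $|k|$ is its parabolic degree. Let $\dot W$ be an $\R^n$-valued white noise on $\R\times\R^d$.

\begin{assumption}\label{a:main}
The noise is the space-time convolution $\xi=J*\dot W$, and one of the following holds:
\begin{itemize}
\item $d=4$ and $\bar\delta\in(0,\frac12]$. The function $J$ is supported in $\{|z|\le1\}$, radial in $x$ and smooth away from $0$, and $|D^kJ(z)|\le C_k|z|^{\bar\delta-6-|k|}$ for all $k$.
\item $d=3$, $\bar\delta=\frac12$ and $J$ is the Dirac mass.
\end{itemize}
\end{assumption}

In both cases $\xi$ has every regularity below $\bar\delta-3$. Fix a smooth $\rho$ with integral one, supported in $\{|z|\le1\}$ and radial in $x$. Set $\rho_\eps(t,x)=\eps^{-d-2}\rho(t/\eps^2,x/\eps)$, $J_\eps=\rho_\eps*J$ and $\xi_\eps=J_\eps*\dot W$. With $\LL=\partial_t-\Delta$, the regularized equation is
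\begin{equation}\label{e:main}
\LL\phi+\mu\phi+|\phi|^2\phi=C_\eps\phi+\sigma\xi_\eps ,
\end{equation}
where $C_\eps$ is the BPHZ constant.

In Section 3 we recall an explicit stationary random distribution $\psi_\eps$, $\eps\in[0,1]$, which collects the terms of negative regularity in the perturbative expansion. Solutions have the form $\phi=\psi_\eps+v$ with $v$ continuous. For $\eps>0$ a solution of \eqref{e:main} is a classical solution. For $\eps=0$ it is a solution in the sense of regularity structures (Definition \ref{d:sol}). Both notions are local, and neither restricts the growth at infinity.

\begin{theorem}\label{t:wp}
Suppose Assumption \ref{a:main} holds. Let $\mu\in\R$, $\sigma>0$ and $\eps\in[0,1]$. Almost surely, for every $t_0\in\R$ and $v^{\rm in}\in C(\R^d,\R^n)$, there is exactly one solution $\psi_\eps+v_\eps$ on $(t_0,\infty)\times\R^d$ such that $v_\eps$ extends continuously to $t=t_0$ with value $v^{\rm in}$. The map $v^{\rm in}\mapsto v_\eps$ is continuous for locally uniform convergence. As $\eps\to0$, $v_\eps\to v_0$ in probability, locally uniformly on $[t_0,\infty)\times\R^d$.
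\end{theorem}

\begin{theorem}\label{t:erg}
Suppose Assumption \ref{a:main} holds and $\mu>0$. There is $\sigma_0>0$ such that the following holds for $0<\sigma\le\sigma_0$ and $\eps\in[0,1]$, with constants independent of $\eps$.
\begin{itemize}
\item[(i)] Almost surely there is exactly one solution $\phi^*_\eps$ on $\R\times\R^d$. Its law is invariant under time translations, isometries of $\R^d$ and $O(n)$. For every test function $\varphi$ and $p<\infty$, $\phi_\eps^*(\varphi)\to\phi_0^*(\varphi)$ in $L^p(\PP)$ as $\eps\to0$.
\item[(ii)] For $t\ge3$ there is a random variable $\mathcal B_t$ with $\|\mathcal B_t\|_{L^p(\PP)}\le C_pe^{-c_pt}$ for all $p<\infty$, where $c_p>0$, such that almost surely every solution $\phi$ on $(0,\infty)\times\R^d$ satisfies
$$\sup_{|x|\le1}|(\phi-\phi^*_\eps)(t,x)|\le\mathcal B_t.$$
\item[(iii)] Let $O_1,O_2$ be Lipschitz functions of finitely many variables $\phi^*_\eps(\varphi)$, $\varphi\in C_c^\infty$, and let $O_2^{(t,x)}$ be the translate of $O_2$. Then
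$$|\mathrm{Cov}(O_1,O_2^{(t,x)})|\le Ce^{-c(|t|+|x|)},$$
where $c>0$ does not depend on $O_1,O_2$.
\end{itemize}
\end{theorem}

\begin{remark}
i) The starting point is the method of \cite{GH18,ZZ18}. There the solution is split into a small rough part and a regular part, at a scale adapted to its size, and the regular part is bounded by a weighted maximum principle. In \cite{ZZ18}, terms that are too large to be perturbations are kept inside the maximum principle because they have the right sign.

We apply this to the difference of two solutions. At time $t$ a solution can be of size $t^{-1/2}$, so the linearized cubic term can be of the non-integrable size $1/t$. This term is monotone, and we keep it. Every term involving the noise is smaller by a positive power of $t$. The outcome is a local maximum principle for the difference, Proposition \ref{p:diff}, which holds however long the expansion is. Since it is local, we may use a different, resampled model on each short time interval. This gives the independence needed for exponential rates.

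ii) Proposition \ref{p:apriori} is a vector-valued form of the bound in \cite{CMW23}, and its proof uses the iteration of \cite{MoW20}; see also \cite{CG25}. The use of touching functions follows the perturbed test function method \cite{Eva89}. Exponential weights were used for uniqueness in \cite{HL18,MW17a,GH18}. Moment bounds obtained by counting time steps appear in \cite{CLL13,KT22,DHYZ25}. The absence of growth conditions has a deterministic counterpart in \cite{Bre84}.

iii) For $d=3$ and $n=1$, the results of \cite{DHYZ25} also cover rougher initial data and reflection positivity, which we do not treat. For $d=4$ the noise is correlated in time, so Theorem \ref{t:erg} is stated for stationary solutions and not for a Markov semigroup.
\end{remark}

Section 2 contains the maximum principle and a splitting lemma for modelled distributions. In Section 3 we decompose the equation and state the results on the BPHZ model that we use. Section 4 contains the uniform estimates and ends with the proofs of both theorems. A probabilistic estimate is proved in Appendix A. Appendix B treats periodic and smooth noise.

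\section{Preliminaries}

Let $B_R(x)=\{y:|y-x|\le R\}$, $B_R=B_R(0)$ and $Q_\lambda(z)=[t-\lambda^2,t]\times B_\lambda(x)$. If $z'\in Q_{\lambda'}(z)$, then $Q_\lambda(z')\subset Q_{\lambda+\lambda'}(z)$. We use the Euclidean norm on $\R^n$ and write $\|g\|_D=\sup_D|g|$. ``Near $D$'' means on an open set containing $D$. Constants may depend on $d,n,\mu$ and on the fixed exponents and kernels, but never on $\eps$.

\subsection{Maximum principle}

If $h$ is continuous, $\R^n$-valued and $\LL h$ is bounded, then Kato's inequality
\begin{equation}\label{e:kato}
\LL|h|\le\mathbf 1_{h\ne0}\,|h|^{-1}h\cdot\LL h
\end{equation}
holds in the sense of distributions. It follows by computing $\LL(|h|^2+\eta)^{1/2}$ and letting $\eta\to0$.

\begin{lemma}\label{l:max}
Let $M\ge0$, and let $h$ and $g$ be continuous on $Q_\lambda(z)$, with values in $\R^n$ and $\R$.
\begin{itemize}
\item[(i)] If $\big|\LL h+|h|^2h\big|\le M$, then $\|h\|_{Q_{\lambda/2}(z)}\le C(\lambda^{-1}+M^{1/3})$.
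\item[(ii)] If $\LL g\le-M$, then $g(z)\le\sup_{Q_\lambda(z)}g-M\lambda^2/(2d+1)$.
\end{itemize}
\end{lemma}

\begin{proof}
Take $z=0$. In (i), \eqref{e:kato} gives $\LL|h|+|h|^3\le M$. The function
$$b=M^{1/3}+(t+\lambda^2)^{-1/2}+2\sum_{i,\pm}(\lambda\pm x_i)^{-1}$$
satisfies $\LL b+b^3\ge M$ and is infinite on the parabolic boundary. Hence $|h|\le b$.

In (ii), let $p=(\lambda^2+t-\sum_ix_i^2)/(2d+1)$. Then $\LL p=1$, and $p\le0$ on the parabolic boundary. Apply the weak maximum principle to $g+Mp$.
\end{proof}

\subsection{Calculus of modelled distributions}

We use the notation of \cite{Hai14}. Fix an irrational $\delta<\bar\delta$ close to $\bar\delta$, fix $\gamma\in(2-2\delta,2)$, and set $\gamma_0=\gamma-2+2\delta\in(0,1)$. We work in the regularity structure that \cite{BHZ19} associates with \eqref{e:formal}, truncated at homogeneity $3$. The noise symbols $\Xi=(\Xi_1,\dots,\Xi_n)$ have homogeneity $\delta-3$. If the tree $\tau$ contains $k(\tau)$ noises, its homogeneity $|\tau|$ lies in $k(\tau)\delta+\mathbb Z$. The projection onto homogeneities below $\alpha$ is $\QQ_{<\alpha}$.

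The abstract integration map $\II$ corresponds to a truncation $K$ of the heat kernel. The kernel $K$ is supported in $\{|z|\le1,\ t\ge0\}$, is radial in $x$, agrees with the heat kernel near $0$, and annihilates polynomials of degree at most $3$. Thus $\LL K$ is the Dirac mass plus a smooth function $\tilde K$ that vanishes near $0$. All models $(\Pi,\Gamma)$ are admissible for $K$. We write $\RR$ for the reconstruction operator and $\mathcal K$ for the lift of $K$.

Let $N(z)$ be the smallest $N\ge1$ such that
$$|(\Pi_{z'}\tau)(\varphi^\lambda_{z'})|\le N^{k(\tau)}\lambda^{|\tau|},\qquad |\langle\tau',\Gamma_{z'z''}\tau\rangle|\le N^{k(\tau)-k(\tau')}|z'-z''|^{|\tau|-|\tau'|}.$$
Here $z',z''$ range over the points within distance $10$ of $z$, $\lambda\le1$, $\varphi$ ranges over the usual test functions, $k(\tau)\ge1$ and $k(\tau')<k(\tau)$. The other entries of $\Pi$ and $\Gamma$ come from polynomials and obey universal bounds. Put $N(D)=\sup_{z\in D}N(z)$. The model is \emph{normalized at $z$} if $N(z)=1$.

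For $F\in\DD^\beta$ and $\lambda\le1$, let $\|F\|_{\lambda;D}$ be the supremum of
$$\lambda^\alpha|F(z)|_\alpha\qquad\text{and}\qquad\lambda^\beta\,\frac{|F(z)-\Gamma_{zz'}F(z')|_\alpha}{|z-z'|^{\beta-\alpha}}$$
over $\alpha<\beta$ and $z,z'\in D$ with $0<|z-z'|\le\lambda$. Two such points lie in the cylinder of radius $\lambda$ at the later one, so
\begin{equation}\label{e:cover}
\|F\|_{\lambda;D}\le\sup_{z\in D}\|F\|_{\lambda;Q_\lambda(z)}.
\end{equation}

For the rest of this section, the model is normalized at a point within distance $1$ of the sets considered. A parabolic dilation turns $\|\cdot\|_{\lambda;D}$ into the usual norm and preserves the bound on $\Gamma$. Hence truncation is bounded for these norms, and \cite[Theorem 4.7]{Hai14} gives
\begin{equation}\label{e:prod}
\|F_1F_2\|_{\lambda;D}\le C\|F_1\|_{\lambda;D}\|F_2\|_{\lambda;D}.
\end{equation}
If $V\in\DD^\gamma$ takes values in a function-like sector, then $\RR V$ is its coefficient of $\mathbf 1$, and for $m\ge1$
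\begin{equation}\label{e:scale}
\|V\|_{\lambda/m;D}\le\|V\|_{\lambda;D}\le Cm^2\|V\|_{\lambda/m;D}.
\end{equation}
For the second inequality, bound increments over distances larger than $\lambda/m$ by the pointwise terms.

The next lemma takes the place of the localization operators of \cite{GH18,ZZ18}.

\begin{lemma}\label{l:split}
Let $\lambda$ be smaller than a fixed constant, and write $Q_r=Q_r(z)$. Let $V\in\DD^\gamma$ and $G\in\DD^{\gamma_0}$ be defined near $Q_\lambda$, with values in a function-like sector and in a sector of regularity larger than $-2$ respectively. Suppose that $V-\QQ_{<\gamma}\II G$ takes values in the polynomials, and that $v=\RR V$ satisfies $\LL v=\RR G+q$ with $q$ continuous. Then $v=y+h$ on $Q_{3\lambda/4}$, where $y,h$ are continuous and
\begin{equation}\label{e:split1}
\|y\|_{Q_{3\lambda/4}}\le C\lambda^2\|G\|_{\lambda;Q_\lambda},\qquad\LL h=q.
\end{equation}
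Moreover,
\begin{equation}\label{e:split2}
\|V\|_{\lambda;Q_{\lambda/2}}\le C\big(\|v\|_{Q_\lambda}+\lambda^2\|q\|_{Q_\lambda}+\lambda^2\|G\|_{\lambda;Q_\lambda}\big).
\end{equation}
\end{lemma}

\begin{proof}
Take $z=0$. Choose a smooth $\chi$, compactly supported in the domain of $G$ and equal to $1$ near $Q_{3\lambda/4}$. On $\{t\le0\}$ we require that $\chi$ vanish outside $Q_{7\lambda/8}$ and that $|D^k\chi|\le C_k\lambda^{-|k|}$. Identify $\chi$ with its Taylor jet and set $Y=\QQ_{<\gamma}\mathcal K(\chi G)$.

Fix $\eta\in(-2,-1)$ below the regularity of the sector of $G$. Let $|||\cdot|||_{\beta,\eta;T}$ be the norm of $\DD^{\beta,\eta}$ on $\{t_0<t\le t_0+T\}$, with singularity at $t=t_0$. By \cite[Theorem 7.1]{Hai14}, for $T\le1$,
$$|||\mathcal K(\mathbf 1_{t>t_0}F)|||_{\gamma_0+2,0;T}\le CT^{(\eta+2)/2}|||F|||_{\gamma_0,\eta;T}.$$
We use this with $F=\chi G$, $t_0=-2\lambda^2$ and $T=2\lambda^2$. Since $\chi$ and $K$ have compact support, only the model near $0$ enters. On $Q_\lambda$ the parabolic distance to $\{t=t_0\}$ lies between $\lambda$ and $2\lambda$. So the norm on the right is at most $C\lambda^{-\eta}\|G\|_{\lambda;Q_\lambda}$ by \eqref{e:prod}, and the norm on the left controls $\|Y\|_{\lambda;Q_\lambda}$. Therefore
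$$\|Y\|_{\lambda;Q_\lambda}\le C\lambda^2\|G\|_{\lambda;Q_\lambda}.$$

Let $y=\RR Y=K*\RR(\chi G)$ and $h=v-y$. As $\tilde K$ vanishes near $0$ and $\lambda$ is small, $\LL y=\RR G$ in $Q_{3\lambda/4}$. This proves \eqref{e:split1}. On $Q_{3\lambda/4}$, $V-Y$ takes values in the polynomials, so it is the Taylor jet of $h$. Since $\gamma<2$, the interior estimate for the heat equation gives
$$\|V-Y\|_{\lambda;Q_{\lambda/2}}\le C\big(\|h\|_{Q_{3\lambda/4}}+\lambda^2\|q\|_{Q_{3\lambda/4}}\big),$$
and \eqref{e:split2} follows.
\end{proof}

\section{Structure of the solution}

We first remove the terms of negative homogeneity, as in \cite{BCCH21,CMW23}. Define $\Psi$ recursively by
$$\Psi=\II\Theta,\qquad\Theta=\sigma\Xi-\QQ_{<-2}(|\Psi|^2\Psi).$$
It is a finite sum of trees. A tree with $k$ noises in $\Psi$ has homogeneity $k\delta-1<0$, and its coefficient is a multiple of $\sigma^k$. The structure group fixes $\Psi$ and $\Theta$. Hence $\zeta=\Pi_z\Theta$ does not depend on $z$, and we set $\psi=K*\zeta$.

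For the remainder $V$ define
$$G(V)=\QQ_{<\gamma_0}\Big[|V|^2V-|\Psi+V|^2(\Psi+V)+\QQ_{<-2}(|\Psi|^2\Psi)-\mu\Psi\Big].$$
Every term of $G(V)$ contains a factor $\Psi$ and is at most quadratic in $V$.

Let $\mathcal U$ and $\mathcal F$ be the smallest spaces with the following properties. The space $\mathcal U$ contains the polynomials and $\II\mathcal F$. The space $\mathcal F$ is stable under multiplication by polynomials. It contains $\tau_1uu'$ and $\tau_1\tau_2u$, and also $\tau_1\tau_2\tau_3$ if this has homogeneity above $-2$, whenever the $\tau_i$ are trees of $\Psi$ and $u,u'\in\mathcal U$. Both spaces are sectors. The sector $\mathcal F$ has regularity above $-2$, $\mathcal U$ is function-like, and $G$ maps $\DD^\gamma(\mathcal U^n)$ to $\DD^{\gamma_0}(\mathcal F^n)$.

Let $Z_\eps$ be the BPHZ model of $\xi_\eps$. We write $\psi_\eps$ and $N_\eps$ for the associated objects. The following results are known.

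\begin{theorem}\label{t:input}
Suppose Assumption \ref{a:main} holds.
\begin{itemize}
\item[(i)] {\rm(\cite{CH16,HS24}; see \cite[Section 2.8]{BCCH21})} On every compact set, all moments of the norm of $Z_\eps$ are bounded uniformly in $\eps\in(0,1]$. As $\eps\to0$, $Z_\eps$ converges in every $L^p(\PP)$ to a model $Z_0$.
\item[(ii)] {\rm(\cite[Sections 3--5]{BCCH21}; see also \cite{CMW23})} Let $\eps>0$. There is a constant $C_\eps$, depending on $\sigma$ and the law of $\xi_\eps$, with the following property. Let $V\in\DD^\gamma(\mathcal U^n)$ on an open set, and suppose that $V-\QQ_{<\gamma}\II G(V)$ takes values in the polynomials. Then $v=\RR V$ and $\phi=\psi_\eps+v$ satisfy
$$\zeta+\RR G(V)-\mu v-|v|^2v=\sigma\xi_\eps-\mu\phi-|\phi|^2\phi+C_\eps\phi.$$
\end{itemize}
\end{theorem}

Part (ii) is the formula of \cite{BCCH21} for the renormalized nonlinearity of a coherent expansion. By power counting, the counterterm in that formula is a combination of constants, $\phi_j$, $\phi_j\phi_l$ and $\partial_i\phi_j$. Invariance under $O(n)$ and under spatial reflections leaves only a multiple of $\phi$.

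We record two consequences. First, all kernels have compact support, so the restriction of $Z_\eps$ to a set depends only on $\dot W$ within a fixed distance of that set. Hence Theorem \ref{t:input} holds, with the same $C_\eps$, for the periodic repetition of the restriction of $\dot W$ to $\R\times B_R$, if $R$ is large.

Second, the two quantities in the definition of $N$ are polynomials in $\dot W$ of degree at most $k(\tau)$ and $k(\tau)-k(\tau')$. Hypercontractivity for Banach-valued Gaussian polynomials \cite{Bog98} therefore bounds the $L^p$ norm of $N_\eps$ on a unit cube by $C\sqrt p$. By stationarity and a union bound, for $T,R\ge1$ and $\eps\in[0,1]$,
\begin{equation}\label{e:tail}
\PP\big(N_\eps([-T,T]\times B_R)>y\big)\le CTR^de^{-cy^2}.
\end{equation}

\begin{definition}\label{d:sol}
Fix a model, an open set $U\subset\R\times\R^d$ and a continuous $f:U\to\R^n$. A \emph{solution on $U$ with forcing $f$} is a $\mathcal U^n$-valued $V$, locally in $\DD^\gamma$ on $U$, such that $V-\QQ_{<\gamma}\II G(V)$ takes values in the polynomials and $v=\RR V$ satisfies
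\begin{equation}\label{e:v}
\LL v+\mu v+|v|^2v=\RR G(V)-\tilde K*\zeta+f.
\end{equation}
We also call $\phi=\psi+v$ a solution. If no forcing is mentioned, $f=0$.
\end{definition}

For the model $Z_\eps$ with $\eps>0$, Theorem \ref{t:input}(ii) shows that $\phi$ solves \eqref{e:main} with $f$ added to the right-hand side. The converse is Proposition \ref{p:lift}.

Any model can be normalized at a given point $z$. Let $D\tau=N(z)^{k(\tau)}\tau$. Then $(\Pi D^{-1},D\Gamma D^{-1})$ is an admissible model normalized at $z$. The map $V\mapsto DV$ sends solutions to solutions, with $\sigma$ replaced by $\sigma N(z)$, and it does not change $\zeta$, $\psi$ or $v$. All norms near $z$ are taken after this normalization.

Suppose $\Lambda\le1$ and $\sigma N(z)\Lambda^\delta\le\theta\le1$. Since $k\delta<1$ for the trees of $\Psi$, on $Q_1(z)$ we have
\begin{equation}\label{e:psi}
\|\Psi\|_{\Lambda;Q_1(z)}+|\tilde K*\zeta|\le C\theta\Lambda^{-1}.
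\end{equation}
By \eqref{e:prod}, for $Q\subset Q_1(z)$,
\begin{align}
\|G(V)\|_{\Lambda;Q}&\le C\theta\Lambda^{-1}\big(\Lambda^{-1}+\|V\|_{\Lambda;Q}\big)^2,\label{e:G}\\
\|G(V)-G(\bar V)\|_{\Lambda;Q}&\le C\theta\Lambda^{-1}\big(\Lambda^{-1}+\|V\|_{\Lambda;Q}+\|\bar V\|_{\Lambda;Q}\big)\|V-\bar V\|_{\Lambda;Q}.\label{e:dG}
\end{align}

\section{Uniform estimates}

Sections 4.1--4.4 are deterministic and apply to any admissible model. We use two small constants $\lambda_0\le\frac18$ and $\theta_0\le1$, fixed in the first two proofs, with $1/\lambda_0$ an integer. For $0<\theta\le\theta_0$, we call $Q_\lambda(z)$ \emph{$\theta$-small} if
$$\lambda\le\lambda_0,\qquad\sigma N(z)\lambda^\delta\le\theta,\qquad\lambda^3\|f\|_{Q_\lambda(z)}\le1.$$
For two solutions $V,\bar V$ with the same model and forcing we write
$$W=V-\bar V,\qquad w=v-\bar v=\phi-\bar\phi,\qquad u=e^{\mu t}|w|.$$

\subsection{Bound for $V$ in $\DD^\gamma$}

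\begin{proposition}\label{p:apriori}
If $V$ is a solution near a $\theta_0$-small cylinder $Q_\lambda(z)$, then
$$\|V\|_{\lambda;Q_{\lambda/2}(z)}\le C\lambda^{-1}.$$
\end{proposition}

\begin{proof}
We first show that there is $m\ge16$ such that, whenever $Q_\Lambda(z')\subset Q_\lambda(z)$,
\begin{equation}\label{e:double}
\|V\|_{\Lambda/m;Q_\Lambda(z')}\le\frac m\Lambda\quad\Longrightarrow\quad\|V\|_{2\Lambda/m;Q_{2\Lambda/m}(z')}\le\frac m{2\Lambda}.
\end{equation}
Given $m$, we require $m^8\theta_0\le1$ and $m|\mu|\lambda_0^2\le1$. The constants in this step do not depend on $m$, and all cylinders are centred at $z'$.

Assume the left side of \eqref{e:double}. By \eqref{e:scale}, $\|V\|_{\Lambda;Q_\Lambda}\le Cm^3/\Lambda$. By \eqref{e:G},
$$\|G(V)\|_{\Lambda';Q_{\Lambda'}}\le Cm^{-2}\Lambda^{-3}\qquad\text{for }\Lambda'=\Lambda\text{ and }\Lambda'=\Lambda/4.$$
Apply Lemma \ref{l:split} on $Q_\Lambda$ with $q=f-\tilde K*\zeta-\mu v-|v|^2v$. We get $v=y+h$ with $|y|\le Cm^{-2}/\Lambda$. Since $|v|\le m/\Lambda$, \eqref{e:psi} gives
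$$\big|\LL h+|h|^2h\big|\le|f|+|\tilde K*\zeta|+|\mu v|+C(|v|^2+|y|^2)|y|\le C\Lambda^{-3}\quad\text{on }Q_{3\Lambda/4}.$$
By Lemma \ref{l:max}(i), $|v|\le C/\Lambda$ on $Q_{\Lambda/4}$, and hence $|q|\le C\Lambda^{-3}$ there. Now \eqref{e:split2} on $Q_{\Lambda/4}$ gives $\|V\|_{\Lambda/4;Q_{\Lambda/8}}\le C_*/\Lambda$ for a constant $C_*$. Taking $m=\max(16,2C_*)$ proves \eqref{e:double}.

For $k\ge1$ let $\Lambda_k=2^{-k}\lambda$ and $D_k=Q_{\lambda-\Lambda_k}(z)$. Consider the bound $\|V\|_{\Lambda_k/m;D_k}\le m/\Lambda_k$. It holds for large $k$, because the left side is at most $\|V\|_{\lambda;Q_\lambda(z)}<\infty$. If $z'\in D_k$, then $Q_{\Lambda_{k+1}}(z')\subset D_{k+1}$. So by \eqref{e:double} and \eqref{e:cover}, the bound for $k+1$ implies the bound for $k$. The case $k=1$ and \eqref{e:scale} finish the proof.
\end{proof}

In particular, if $f=0$ and $V$ is a solution near $Q_r(z)$ with $r\le1$, then
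\begin{equation}\label{e:sup}
|v(z)|\le C\big(r^{-1}+(\sigma N(z))^{1/\delta}\big).
\end{equation}

\subsection{Bound for $W$ in $\DD^\gamma$}

\begin{proposition}\label{p:diff}
Let $V,\bar V$ be solutions near a $\theta$-small cylinder $Q=Q_\lambda(z)$.
\begin{itemize}
\item[(i)] We have $\|W\|_{\lambda/8;Q_{\lambda/8}(z)}\le C\|w\|_Q$.
\item[(ii)] If $b$ is smooth, $u\le b$ on $Q$ and $u(z)=b(z)$, then
$$\inf_Q\LL b\le C_1\theta\lambda^{-2}\sup_Qb.$$
\end{itemize}
\end{proposition}

\begin{proof}
We have
$$\LL w=\RR\big(G(V)-G(\bar V)\big)-(A+\mu)w,$$
where $A$ is the average of the Jacobian of $v\mapsto|v|^2v$ over the segment from $\bar v$ to $v$. The matrix $A$ is symmetric and non-negative. By Proposition \ref{p:apriori}, $|A|\le C\lambda^{-2}$ on $Q_{\lambda/2}(z)$. By the same proposition, \eqref{e:scale} and \eqref{e:dG},
\begin{equation}\label{e:dG2}
\|G(V)-G(\bar V)\|_{\Lambda;Q_\Lambda(z')}\le C\theta\Lambda^{-2}\|W\|_{\Lambda;Q_\Lambda(z')}\qquad\text{if }Q_\Lambda(z')\subset Q_{\lambda/2}(z).
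\end{equation}

(i) We use the absorption argument of \cite{Sim97}. Let $S$ be the supremum of $\|W\|_{\Lambda;Q_\Lambda(z')}$ over all $(\Lambda,z')$ with $Q_{4\Lambda}(z')\subset Q_{\lambda/2}(z)$. It is finite by \eqref{e:scale}. For such a pair, \eqref{e:split2} at scale $2\Lambda$ and \eqref{e:dG2} give
$$\|W\|_{\Lambda;Q_\Lambda(z')}\le C\|w\|_Q+C\theta\|W\|_{2\Lambda;Q_{2\Lambda}(z')}.$$
By \eqref{e:scale} and \eqref{e:cover}, the last norm is at most
$$C\sup_{z''\in Q_{2\Lambda}(z')}\|W\|_{\Lambda/2;Q_{\Lambda/2}(z'')}\le CS,$$
since $Q_{2\Lambda}(z'')\subset Q_{4\Lambda}(z')$. Thus $S\le C\|w\|_Q+C\theta S$. We fix $\theta_0$ so small that the last term can be absorbed.

(ii) Apply Lemma \ref{l:split} on $Q_{\lambda/8}(z)$. By (i) and \eqref{e:dG2}, on $Q_{\lambda/16}(z)$ we have $w=y+h$ with
$$|y|\le C\theta\|w\|_Q,\qquad(\LL+\mu)h=-Ah-(A+\mu)y.$$
As $h\cdot Ah\ge0$, \eqref{e:kato} gives $(\LL+\mu)|h|\le C\theta\lambda^{-2}\|w\|_Q$.

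Let $\bar b=\sup_Qb$, so that $e^{\mu t}\|w\|_Q\le C\bar b$ on $Q$. On $Q_{\lambda/16}(z)$, the function $g=e^{\mu t}|h|-b$ satisfies
$$g\le C\theta\bar b,\qquad g(z)\ge-C\theta\bar b,\qquad\LL g\le C\theta\lambda^{-2}\bar b-\inf_Q\LL b.$$
If the last bound is non-negative, we are done. Otherwise Lemma \ref{l:max}(ii) shows that its absolute value is at most $C\theta\lambda^{-2}\bar b$.
\end{proof}

\subsection{Bound for $w$ on a short time interval}

Let $I$ be an interval of length $\ell\le\lambda_0^2$ and let $B$ be a cube. We call $I\times B$ \emph{$\theta$-good} if
$$\sigma N(I\times B)\ell^{\delta/2}\le\theta,\qquad\ell^{3/2}\|f\|_{I\times B}\le1.$$
By translation we take $I=[0,\ell]$ and $B=B_R$, with $R\ge2$.

For $t,r>0$ let $\beta(t,r)=t\,r^{-3}e^{4t-r}$. Set $\beta(0,\cdot)=0$, and $\beta(t,0)=\infty$ for $t>0$. Then
\begin{equation}\label{e:beta}
(\partial_t-\partial_r^2)\beta=\Big(\frac1t+3-\frac{12}{r^2}-\frac6r\Big)\beta\ge\Big(\frac1t-\frac{15}{r^2}\Big)\beta\ge0\qquad\text{if }r\ge4\sqrt t.
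\end{equation}
A \emph{barrier} is a finite sum, with non-negative coefficients, of the functions $\beta(t,R\pm x_i)$ and of the caloric functions $e^{\pm\nu x_i+\nu^2t}$ with $0\le\nu\le8$. The terms with $\beta$ allow for lateral boundary values of size $t^{-1/2}$.

\begin{lemma}\label{l:step}
There is $C_2$ such that the following holds for $\theta\le\theta_1:=\min(\theta_0,1/C_2)$. Let $[0,\ell]\times B_R$ be $\theta$-good. Let $V,\bar V$ be solutions near $(0,\ell]\times B_R$ such that $w$ extends continuously to $t=0$. If $b$ is a barrier with $u\le b$ on $\{t=0\}$ and on $\{R-|x|\le5\sqrt t\}$, then $u\le e^{C_2\theta}b$ on $[0,\ell]\times B_R$.
\end{lemma}

\begin{proof}
By adding a small constant we may assume $\inf b>0$. Let $g(t)=C_2\theta(t/\ell)^{\delta/2}$, so that $0\le g\le1$. The function $u/(e^gb)$ is upper semicontinuous, so it attains its maximum $\kappa$ at some $z=(t,x)$. Suppose $\kappa>1$. Then $t>0$ and $R-|x|>5\sqrt t$.

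The cylinder $Q=Q_{\sqrt t/2}(z)$ is $\theta(t/\ell)^{\delta/2}$-small. On $Q$ the barrier is smooth, and $\LL b\ge0$ by \eqref{e:beta}. Each term of $b$ varies on $Q$ by at most an absolute factor $C_0$, so $\sup_Qb\le C_0\inf_Qb$.

The function $\tilde b=\kappa e^gb$ satisfies $u\le\tilde b$, with equality at $z$. Since $g'$ is decreasing,
$$\inf_Q\LL\tilde b\ge g'(t)\inf_Q\tilde b\ge\frac{\delta C_2}{2eC_0}\,\frac{\theta(t/\ell)^{\delta/2}}t\,\sup_Q\tilde b.$$
This contradicts Proposition \ref{p:diff}(ii) if $\delta C_2>8eC_0C_1$.
\end{proof}

The lemma can be iterated. Suppose $[0,T]$ is divided into $\NN$ intervals $I$ such that each $I\times B_R$ is $\theta$-good, with $\theta\le\theta_1$. Let $b$ be a barrier made of exponentials only, with $u\le b$ on $\{t=0\}$ and on $\{R-1\le|x|\le R\}$. Since $5\lambda_0\le1$, we obtain
\begin{equation}\label{e:iter}
u\le e^{C_2\theta\NN}b\qquad\text{on }[0,T]\times B_R.
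\end{equation}
The model and the forcing may change from one interval to the next, as long as $w$ is the difference of two solutions on each interval.

\subsection{Bound for $w$ on a finite time interval}

\begin{proposition}\label{p:finite}
Let $f=0$. Given $T$ and $\sigma$, there is $R_0$ such that the following holds if $R\ge R_0$ and $N([0,T]\times B_R)\le R^{\delta/8}$. If $V,\bar V$ are solutions near $(0,T]\times B_{R+1}$ and $w$ extends continuously to $t=0$, then
$$\|w\|_{[0,T]\times B_{R/2}}\le e^{(T+1)\sqrt R}\,\|w(0,\cdot)\|_{B_R}+e^{-R/4}.$$
\end{proposition}

\begin{proof}
Constants in this proof may depend on $T$. Divide $[0,T]$ into $\lceil T\sqrt R\rceil$ intervals of equal length $\ell$. For large $R$ we have $\frac12R^{-1/2}\le\ell\le R^{-1/2}$, and all these intervals are $\theta_1$-good. By Proposition \ref{p:apriori},
\begin{equation}\label{e:lat}
u\le C(t\wedge\ell)^{-1/2}\qquad\text{on }(0,T]\times B_R.
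\end{equation}

Put $w_0=\|w(0,\cdot)\|_{B_R}$. For $r\le5\sqrt t\le1$ we have $\beta(t,r)\ge ct^{-1/2}$. So Lemma \ref{l:step} gives
\begin{equation}\label{e:first}
u\le ew_0+C\sum_{i,\pm}\beta(t,R\pm x_i)\qquad\text{on }[0,\ell]\times B_R.
\end{equation}
For $r\ge5\sqrt\ell$ we have $\beta(\ell,r)\le C\ell^{-1/2}e^{-r}$. Hence, by \eqref{e:lat} and \eqref{e:first}, the barrier
$$b=ew_0+C\ell^{-1/2}\sum_{i,\pm}e^{\pm x_i-R+t}$$
dominates $u$ at $t=\ell$ and on $[\ell,T]\times\{R-1\le|x|\le R\}$. By \eqref{e:iter}, $u\le e^{T\sqrt R}b$ on $[\ell,T]\times B_R$.

Together with \eqref{e:first}, this gives $|w|\le Ce^{T\sqrt R}(w_0+R^{1/4}e^{-R/2})$ on $[0,T]\times B_{R/2}$. The claim follows for large $R$.
\end{proof}

\subsection{Bound for $w$ at large times}

In this subsection $\mu>0$, $\sigma\le1$ and $\eps\in(0,1]$. Set
$$\ell_j=2^{-j}\lambda_0^2,\qquad\theta_2=\min\big(\theta_1,\mu\ell_0/(4C_2)\big),\qquad\nu=\min(1,\sqrt\mu/2).$$

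An interval of level $j\ge0$ is an interval $I=[i\ell_j,(i+1)\ell_j]$ with $i\in\mathbb Z$. Let $I^*$ be the concentric interval of triple length. Enlarge the probability space by independent copies $\dot W_I$ of $\dot W$, one for each $I$, and set
$$\xi^I=J_\eps*\big(\mathbf 1_{t\in I^*}\dot W+\mathbf 1_{t\notin I^*}\dot W_I\big),\qquad f^I=\sigma(\xi_\eps-\xi^I).$$
The noise $\xi^I$ has the law of $\xi_\eps$, so its BPHZ model $Z^I$ has the same constant $C_\eps$. By Proposition \ref{p:lift}, every classical solution of \eqref{e:main} is a solution for the model $Z^I$ with forcing $f^I$.

Fix an integer $T\ge10$ and a cube $B_R(x)$. Call $I$ \emph{bad} if $I\times B_R(x)$ is not $\theta_2$-good for $Z^I$ and $f^I$. Start from the partition of $[0,T]$ into intervals of level $0$, and halve bad intervals until none is left. Let $\NN_R$ be the number of intervals in the final partition. Lemma \ref{l:count} shows that, uniformly in $\eps$,
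\begin{equation}\label{e:count}
\sup_{\sigma\le1}\E e^{p\NN_R}\le e^{C_{p,T}\sqrt R}\quad(p\ge1,\ R\ge2),\qquad\lim_{\sigma\to0}\PP(\NN_R>T/\ell_0)=0.
\end{equation}

\begin{proposition}\label{p:memory}
There is $\sigma_0\in(0,1]$ such that for $\sigma\le\sigma_0$ and every integer $L\ge1$ there is a random variable $\mathcal A_L$ with the following properties. For all $p<\infty$, $\|\mathcal A_L\|_{L^p(\PP)}\le C_pe^{-c_pL}$ with $c_p>0$. Almost surely, any two classical solutions of \eqref{e:main} near $[-L-1,0]\times B_{L+1}$ satisfy $\|w(0,\cdot)\|_{B_1}\le\mathcal A_L$.
\end{proposition}

\begin{proof}
By \eqref{e:sup} and \eqref{e:tail}, on $[-L,0]\times B_L$ we have
$$|w|\le M_L:=C\big(1+N_\eps([-L,0]\times B_L)\big)^{1/\delta},\qquad\|M_L\|_{L^p(\PP)}\le C_pL.$$
For $L<T$ we take $\mathcal A_L=M_L$. Assume from now on that $L\ge T$.

\emph{Step 1: one time slab.} Consider a slab $[-(k+1)T,-kT]\subset[-L,0]$, and shift time so that it becomes $[0,T]$. Fix $x\in B_L$, and let $\NN_R$ refer to $B_R(x)$. Set
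$$S=\sup_{y\in B_L}e^{-\nu|y-x|}|w(0,y)|,\qquad U(R)=\sup\{u(t,y):0\le t\le T,\ y\in B_R(x)\cap B_L\}.$$
If $B_R(x)\subset B_L$, we apply \eqref{e:iter} with the barrier
$$S\sum_{i,\pm}e^{\pm\nu(y-x)_i+\nu^2t}+U(R)\sum_{i,\pm}e^{\pm8(y-x)_i-8(R-1)+64t}.$$
For $R'\le R$ this gives
\begin{equation}\label{e:U}
U(R')\le2d\,e^{C_2\theta_2\NN_R}\Big(e^{\nu R'+\nu^2T}S+e^{-8(R-1-R')+64T}U(R)\Big).
\end{equation}

Let $R_*$ be the smallest power of two, at least $4$, such that $2d\,e^{\NN_R+64T+8}\le e^{R/2}$ for all powers of two $R\ge R_*$. By \eqref{e:count} and Markov's inequality, $\PP(R_*>R)\le C_{p,T}e^{-pR}$ for every $p$, uniformly in $\sigma\le1$ and $\eps$. For powers of two $R\ge R_*$ with $B_R(x)\subset B_L$, \eqref{e:U} gives
\begin{equation}\label{e:U2}
U(R/2)\le e^RS+e^{-3R}U(R).
\end{equation}

Let $\bar R$ be the largest element of $\{0,2,4,8,\dots\}$ not exceeding $L-|x|$. Let $R_1$ be a deterministic power of two with $6R_1\ge64T+16$, to be fixed below, and set
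$$\tilde S=S+e^{R_1-\bar R}e^{\mu T}M_L.$$
Then $U(R)\le e^{\bar R-R_1}\tilde S$ for all $R$. Downward induction in \eqref{e:U2}, starting from $R=2\bar R$, yields
\begin{equation}\label{e:U3}
U(R/2)\le2e^R\tilde S\qquad\text{for all powers of two }R\in[R_*,2\bar R].
\end{equation}
Hence $U(1)\le2e^{R_*}\tilde S$. This also holds if $R_*>2\bar R$, since then $U(1)\le e^{\bar R}\tilde S$.

Next consider the event $\mathcal G=\{R_*\le R_1,\ \NN_{R_1}=T/\ell_0\}$. On $\mathcal G$ we have $C_2\theta_2\NN_{R_1}\le\mu T/4$. If $R_1\le\bar R$, we use \eqref{e:U} with $R'=1$ and $R=R_1$, and bound $U(R_1)$ by \eqref{e:U3}. This gives $U(1)\le10d\,e^{\mu T/2}\tilde S$. If $R_1>\bar R$, then $U(1)\le\tilde S$.

In all cases, since $|w|=e^{-\mu t}u$,
\begin{equation}\label{e:slab}
\|w(T,\cdot)\|_{B_1(x)\cap B_L}\le A_k(x)\tilde S,\qquad A_k(x):=10d\,e^{-\mu T/2}+2e^{R_*}\mathbf 1_{\mathcal G^c}.
\end{equation}

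\emph{Step 2: choice of the constants.} Let $c_\nu=e^\nu\sum_{x\in\mathbb Z^d}e^{-\nu|x|/2}$. First choose $T$ with $10d\,e^{-\mu T/2}\le1/(4c_\nu)$. By the tail bound on $R_*$ and the second part of \eqref{e:count}, we can then choose $R_1$, and then $\sigma_0$, such that $\|2e^{R_*}\mathbf 1_{\mathcal G^c}\|_{L^4(\PP)}\le1/(4c_\nu)$. Thus $\|A_k(x)\|_{L^4(\PP)}\le1/(2c_\nu)$ for all $k$ and $x$.

The family $A_k(\cdot)$ depends only on the $\dot W_I$ with $I$ in the $k$-th slab, and on $\dot W$ at times within distance $4$ of that slab. So these families are independent for even $k$, and also for odd $k$. By the Cauchy--Schwarz inequality, for any points $x_0,\dots,x_k$,
\begin{equation}\label{e:indep}
\|A_0(x_0)\cdots A_k(x_k)\|_{L^2(\PP)}\le(2c_\nu)^{-k-1}.
\end{equation}

\emph{Step 3: sum over paths.} We return to the original time variable. For $x\in\mathbb Z^d\cap B_L$ let $w_k(x)=\|w(-kT,\cdot)\|_{B_1(x)\cap B_L}$, and let $k_L=\lfloor L/T\rfloor$. Since $\bar R\ge(L-|x|)/2-1$, \eqref{e:slab} gives, for $k<k_L$,
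$$w_k(x)\le A_k(x)\Big(\sum_{x'\in\mathbb Z^d\cap B_L}e^{\nu-\nu|x-x'|}w_{k+1}(x')+Ce^{\nu(|x|-L)/2}M_L\Big).$$
We iterate this from $x_0=0$, using $w_{k_L}\le M_L$ and $|x_k|\le\sum_{i\le k}|x_i-x_{i-1}|$. We obtain
$$w_0(0)\le CM_L\Big(\Sigma_{k_L-1}+e^{-\nu L/2}\sum_{k<k_L}\Sigma_k\Big),$$
where
$$\Sigma_k=\sum_{x_1,\dots,x_k\in\mathbb Z^d\cap B_L}\ \prod_{i=0}^kA_i(x_i)\prod_{i=1}^ke^{\nu-\nu|x_i-x_{i-1}|/2}.$$
By \eqref{e:indep}, $\|\Sigma_k\|_{L^2(\PP)}\le2^{-k}$. So this bound on $w_0(0)$ has expectation at most $Ce^{-cL}$.

The bound does not depend on the two solutions, and the set of solutions depends only on $\dot W$. By Fubini's theorem we may replace the bound by its conditional expectation given $\dot W$. Let $\mathcal A_L$ be the minimum of this conditional expectation and $M_L$. Then $\E\mathcal A_L^p\le(\E\mathcal A_L)^{1/2}(\E M_L^{2p-1})^{1/2}$, which gives the remaining moments.
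\end{proof}

We now combine these estimates.

\begin{proof}[Proof of Theorem \ref{t:wp}]
Fix $\eps\in[0,1]$. For $\eps>0$, Proposition \ref{p:lift} lets us work with Definition \ref{d:sol}. By \eqref{e:tail} and the Borel--Cantelli lemma, almost surely for every $T$,
\begin{equation}\label{e:BC}
N_\eps([-T,T]\times B_R)\le\tfrac12R^{\delta/8}\qquad\text{for all large integers }R.
\end{equation}
On this event Proposition \ref{p:finite} applies on every bounded time interval, for all large integers $R$. Letting $R\to\infty$ gives uniqueness of $v$, and then of $V$ by Proposition \ref{p:diff}(i). The same estimate gives continuity in $v^{\rm in}$.

For existence, let $R$ be a large integer. Let $Z^{(R)}_\eps$ be the model built from the periodic repetition of the restriction of $\dot W$ to $\R\times B_{2R}$. It agrees with $Z_\eps$ within distance $20$ of $\R\times B_R$. Choose a continuous periodic initial condition equal to $v^{\rm in}$ on $B_{R+2}$. Let $V_\eps^{(R)}$ be the periodic solution from Proposition \ref{p:torus}. It is global by \eqref{e:sup}, and it is a solution for $Z_\eps$ near $(t_0,\infty)\times B_{R+1}$.

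By Proposition \ref{p:finite}, for every $T$ and all large $R$,
$$\|v_\eps^{(R)}-v_\eps^{(R+1)}\|_{[t_0,t_0+T]\times B_{R/2}}\le e^{-R/4}.$$
So $v^{(R)}_\eps$ converges locally uniformly on $[t_0,\infty)\times\R^d$. By Proposition \ref{p:diff}(i), $V^{(R)}_\eps$ converges locally in $\DD^\gamma$ on $\{t>t_0\}$. The limit is a solution, because $G$ and $\RR$ are continuous.

Every sequence $\eps\to0$ has a subsequence $\eps_k$ along which $Z_{\eps_k}$ and all $Z^{(R)}_{\eps_k}$ converge almost surely. Fix $T$, and fix a large $R$ for which \eqref{e:BC} holds with $\eps=0$ on a time interval containing $[t_0,t_0+T]$. Then the hypothesis of Proposition \ref{p:finite} holds for $Z_0$, and for $Z_{\eps_k}$ with $k$ large. Hence on $[t_0,t_0+T]\times B_{R/2}$,
$$|v_{\eps_k}-v_0|\le2e^{-R/4}+|v_{\eps_k}^{(R)}-v_0^{(R)}|.$$
The last term tends to zero uniformly by Proposition \ref{p:torus}. Letting $R\to\infty$ shows that, almost surely, $v_{\eps_k}\to v_0$ locally uniformly for all $t_0$ and $v^{\rm in}$ at once. This implies convergence in probability.
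\end{proof}

\begin{proof}[Proof of Theorem \ref{t:erg}]
We first extend Proposition \ref{p:memory} to $\eps=0$, for solutions on $(-L-2,\infty)\times\R^d$. Restart two such solutions at time $-L-\frac32$. By the previous proof, their remainders are the limits of remainders $v_{\eps_k},\bar v_{\eps_k}$ of classical solutions, along a deterministic sequence $\eps_k$. So the conclusion holds with the lower limit of $\mathcal A_L$ along this sequence. Its moments are bounded by Fatou's lemma. By stationarity, for every $\eps\in[0,1]$ the estimate can be centred at any point $z$. We denote the corresponding variable by $\mathcal A_L(z)$.

(i) Let $v^{[L]}_\eps$ be the remainder of the solution started from $v^{\rm in}=0$ at time $-L$. For $z=(t,x)\in\mathbb Z^{1+d}$ and large $L$,
$$\|(v^{[L]}_\eps-v^{[L+1]}_\eps)(t,\cdot)\|_{B_1(x)}\le\mathcal A_{L+t-2}(z),$$
and the right side is almost surely summable in $L$. Hence $v_\eps^{[L]}(t,\cdot)$ converges locally uniformly for every integer $t$. By Theorem \ref{t:wp}, $v^{[L]}_\eps$ converges locally uniformly in space-time to the remainder $v^*_\eps$ of a solution on $\R\times\R^d$.

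Almost surely $\mathcal A_L(z)\to0$ for all $z\in\mathbb Z^{1+d}$. So any two solutions on $\R\times\R^d$ agree at integer times, and then everywhere by Theorem \ref{t:wp}.

For fixed $z$, $\E|v^*_\eps(z)-v^{[L]}_\eps(z)|\to0$ as $L\to\infty$, uniformly in $\eps\in[0,1]$. Together with Theorem \ref{t:wp}, this gives $v^*_\eps(z)\to v^*_0(z)$ in probability. By \eqref{e:sup} and \eqref{e:tail}, all moments of $v^*_\eps(z)$ are bounded uniformly in $\eps$ and $z$. Also $\psi_\eps(\varphi)\to\psi_0(\varphi)$ in $L^p(\PP)$ by Theorem \ref{t:input}(i). Hence $\phi^*_\eps(\varphi)\to\phi^*_0(\varphi)$ in $L^p(\PP)$.

For $\eps>0$, equation \eqref{e:main} and the law of $\xi_\eps$ have all the stated symmetries. By uniqueness, so does the law of $\phi^*_\eps$. This passes to the limit.

(ii) Take $\mathcal B_t=\mathcal A_{\lfloor t\rfloor-2}((t,0))$.

(iii) By (i) it suffices to treat $\eps>0$. The observables are bounded in $L^2(\PP)$, so we may assume that $D=|t|\vee|x|$ is large. Let $U_1,U_2\subset\R^{1+d}$ be the cubes of half-side $D/3$ centred at $0$ and at $(t,x)$. For $i=1,2$, replace $\dot W$ outside $U_i$ by an independent copy, using a different copy for each $i$. Let $\phi^i$ be the corresponding solution on $\R\times\R^d$. Since $U_1$ and $U_2$ are disjoint, $\phi^1$ and $\phi^2$ are independent.

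Both $\phi^i$ and $\phi^*_\eps$ solve \eqref{e:main} on the concentric cube of half-side $D/3-4$. Apply Proposition \ref{p:memory} with $L=\lfloor D/4\rfloor$ at the points in the supports of the test functions. It shows that replacing $\phi^*_\eps$ by $\phi^1$ in $O_1$, and by $\phi^2$ in $O_2^{(t,x)}$, changes these variables by at most $Ce^{-cD}$ in $L^2(\PP)$. The new variables are independent, and the claim follows.
\end{proof}

\appendix

\section{Extra estimates}

We use the notation of Section 4.5.

\begin{lemma}\label{l:count}
The estimates \eqref{e:count} hold uniformly in $\eps\in(0,1]$.
\end{lemma}

\begin{proof}
Take $x=0$. Fix a level $j$ and write $\ell=\ell_j$. Sums over $I$ run over the $T/\ell$ intervals of this level in $[0,T]$. Let $N^I$ be the function $N$ of the model $Z^I$, and set
$$X_I=\ell^{3/2}\|f^I\|_{I\times B_R},\qquad F_j=\Big(\sum_I(X_I-\tfrac12)_+^2\Big)^{1/2},\qquad n_j'=\sum_I\mathbf 1\{\sigma N^I(I\times B_R)\ell^{\delta/2}>\theta_2\}.$$
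The number $n_j$ of bad intervals of level $j$ is at most $n_j'+4F_j^2$.

\emph{Step 1: one interval.} By Assumption \ref{a:main}, $|D^kJ_\eps(z)|\le C_k|z|^{\bar\delta-4-d/2-|k|}$ uniformly in $\eps$. Hence
\begin{equation}\label{e:J}
\|D^kJ_\eps(t,\cdot)\|^2_{L^2(\R^d)}\le C_k|t|^{\bar\delta-4-|k|}.
\end{equation}
We have $f^I=\sigma J_\eps*(\mathbf 1_{t\notin I^*}(\dot W-\dot W_I))$. On $I\times\R^d$ only time differences of at least $\ell$ contribute, so $\E|D^kf^I|^2\le C_k\sigma^2\ell^{\bar\delta-3-|k|}$ there. Sobolev embedding on the boxes $I\times B_{\sqrt\ell}(x')$, Borell's inequality and a union bound give
$$\PP(X_I>y)\le CR^d\ell^{-d/2}\exp(-cy^2\sigma^{-2}\ell^{-\delta}).$$
Together with \eqref{e:tail}, this shows that the three quantities $\PP(X_I>1)$, $\E(X_I-\frac12)_+^2$ and $\PP(\sigma N^I(I\times B_R)\ell^{\delta/2}>\theta_2)$ are at most
$$\pi_j:=CR^d\ell^{-d/2}\exp(-c\sigma^{-2}\ell^{-\delta}).$$
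In particular $\PP(\NN_R>T/\ell_0)\le2T\pi_0/\ell_0$, which tends to $0$ as $\sigma\to0$.

\emph{Step 2: one level.} Let $a\ge1$. The model $Z^I$ depends only on $\dot W_I$ and on $\dot W$ at times in $I^*$. So the intervals of level $j$ fall into three classes, within each of which the models are independent. By H\"older's inequality,
\begin{equation}\label{e:A1}
\E e^{2an_j'}\le\exp\big(T\ell^{-1}\pi_je^{6a}\big).
\end{equation}

The $X_I$ are not independent, and for them we use Gaussian concentration. Shift $\dot W$ by $g$ and $\dot W_I$ by $g_I$, where $g,g_I\in L^2(\R^{1+d})$. By \eqref{e:J}, $X_I$ changes by at most
$$C\sigma\ell^{3/2}\int_{s\notin I^*}\mathrm{dist}(s,I)^{\bar\delta/2-2}\big(\|g(s)\|_{L^2}+\|g_I(s)\|_{L^2}\big)\,ds.$$
By the Cauchy--Schwarz inequality, the square of this is at most
$$C\sigma^2\ell^{\bar\delta/2+2}\int_{s\notin I^*}\mathrm{dist}(s,I)^{\bar\delta/2-2}\big(\|g(s)\|^2_{L^2}+\|g_I(s)\|^2_{L^2}\big)\,ds.$$
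For every $s$ we have $\sum_{I:\,s\notin I^*}\mathrm{dist}(s,I)^{\bar\delta/2-2}\le C\ell^{\bar\delta/2-2}$. So the squared changes add up to at most $C\ell^{\delta}(\|g\|_{L^2}^2+\sum_I\|g_I\|^2_{L^2})$.

Thus $F_j$ is Lipschitz in Cameron--Martin directions, with constant $C\ell^{\delta/2}$. If $a\ell^\delta\le c$, Gaussian concentration \cite{Bog98} gives
\begin{equation}\label{e:A2}
\E e^{8aF_j^2}\le e^{16a\E F_j^2}\,\E e^{16a(F_j-\E F_j)^2}\le2\exp\big(16aT\ell^{-1}\pi_j\big).
\end{equation}

\emph{Step 3: all levels.} Take $a=a_j=2p(j+1)^2$. Since $\ell_j^{-\delta}$ grows exponentially in $j$, there is $j_0$ with $2^{j_0}\le C_{p,T}\sqrt R$ such that, for $j\ge j_0$ and $\sigma\le1$, we have $a_j\ell_j^\delta\le c$ and the exponents in \eqref{e:A1} and \eqref{e:A2} are at most $1$. By the Cauchy--Schwarz inequality, $\E e^{a_jn_j}\le2e$ for $j\ge j_0$.

As $\sum_jp/a_j\le1$, H\"older's inequality gives
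$$\E\exp\Big(p\sum_{j\ge j_0}n_j\Big)\le2e.$$
In particular the halving stops almost surely. Each halving adds one interval, so $\NN_R\le T2^{j_0}/\ell_0+\sum_{j\ge j_0}n_j$. This proves the first estimate in \eqref{e:count}.
\end{proof}

\section{Well-posedness for periodic noise and the smooth noise case}

\begin{proposition}\label{p:torus}
Let the model, the continuous forcing $f$ and the continuous initial condition $v^{\rm in}$ be periodic in space. There are $t_*\in(t_0,\infty]$ and a periodic solution $V$ on $(t_0,t_*)\times\R^d$ such that $v$ extends continuously to $t_0$ with value $v^{\rm in}$. If $t_*<\infty$, then $v$ is unbounded as $t\uparrow t_*$. For $T<t_*$, the function $v\in C([t_0,T]\times\R^d)$ depends continuously on the model.
\end{proposition}

\begin{proof}
Take $t_0=0$. Let $P$ be the heat kernel and $\mathcal P$ its lift. Consider the fixed point problem
$$V=\QQ_{<\gamma}\mathcal P\,\mathbf 1_{t>0}\big(G(V)-\mu V-|V|^2V\big)+H,$$
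where $H$ is the Taylor jet of $P_tv^{\rm in}+P*(\mathbf 1_{t>0}(f-\tilde K*\zeta))$.

For $\eta<0$ close to $0$, the nonlinearity is strongly locally Lipschitz from $\DD^{\gamma,\eta}$ to $\DD^{\gamma_0,\bar\eta}$ for some $\bar\eta>-2$, and it takes values in a sector of regularity above $-2$ \cite[Proposition 6.12]{Hai14}. So \cite[Theorem 7.8, Proposition 7.11, Corollary 7.12]{Hai14} give a maximal solution. It exists until $\|v(t)\|_{\mathcal C^\eta}$ blows up, and before that time it depends continuously on the model in $\DD^{\gamma,\eta}$.

It satisfies Definition \ref{d:sol}, because $\II(\mu V+|V|^2V)$ has homogeneity at least $2$. Finally, $v-P_tv^{\rm in}$ is the heat convolution of a distribution of regularity above $-2$, which is supported in $\{t\ge0\}$ and depends continuously on the model. This gives continuity at $t=0$ and continuous dependence in the uniform norm.
\end{proof}

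\begin{proposition}\label{p:lift}
Let $\eps>0$ and let $f$ be smooth on an open set $U$. A function $\phi$ is a classical solution on $U$ of \eqref{e:main} with $f$ added to the right-hand side if and only if $\phi=\psi_\eps+\RR V$ for a solution $V$ on $U$ with model $Z_\eps$ and forcing $f$.
\end{proposition}

\begin{proof}
If $V$ is a solution, then $\phi$ solves the equation in the sense of distributions, by Theorem \ref{t:input}(ii). It is smooth by parabolic regularity.

Conversely, let $\phi$ be a classical solution and let $D\subset U$ be compact. Repeat $\dot W$ periodically, with a period so large that the model is unchanged on a large neighbourhood of $D$. Multiply $\phi$ by a smooth cutoff, compactly supported in $U$ and equal to $1$ near $D$, and extend the product to a periodic function $\tilde\phi$. Then $\tilde\phi$ solves \eqref{e:main} for the periodic noise, with a smooth forcing $\tilde f$ that equals $f$ near $D$.

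Apply Proposition \ref{p:torus} with forcing $\tilde f$ and initial condition $(\tilde\phi-\psi)(t_0)$, where $t_0$ precedes all times in $D$. By the first part and classical uniqueness on the torus, $\psi+v=\tilde\phi$ on $(t_0,t_*)$. Hence $t_*=\infty$, and we have the required $V$ near $D$. By Proposition \ref{p:diff}(i), $V$ is determined by $v$, so these local solutions fit together on $U$.
\end{proof}

\end{document}
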